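\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\lesa}{\lesssim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Soliton Resolution for Generic Nonlinear Dirac Equations on $\RR^{1+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic gauge invariant nonlinearity of cubic size, every finite charge solution of the massive Dirac equation on $\RR^{1+1}$ splits into solitary waves and a weakly dispersive remainder, outside a set of times of density zero. No smallness, symmetry, or a priori bound is assumed.
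\end{abstract}
\maketitle

\section{Introduction}

This article concerns large solutions $\psi=(u,v):\RR^{1+1}\to\CC^2$ of the nonlinear Dirac equation
\begin{equation}\label{eqn - dirac}
\begin{split}
(\p_t+\p_x)u&=iv+i\p_{\bar u}W(u,v),\\
(\p_t-\p_x)v&=iu+i\p_{\bar v}W(u,v),
\end{split}
\end{equation}
where the interaction is given by a bounded real function $g$ on $\RR^2\times\TT$ through
$$ W=|u|^2|v|^2\,g(I),\qquad I=(a,b,\vartheta)=\big(\ln|u|,\ \ln|v|,\ \arg(u\bar v)\big). $$
The Thirring model is $g=1$, and the Gross-Neveu model is $g=2\cos^2\vartheta$. In general we ask only that $W$ is gauge invariant and no larger than the Thirring interaction. As in the coupled mode equations of optics \cite{Pelinovsky}, Lorentz invariance is not imposed.

For equations of this type, data of finite charge $Q=\|\psi(0)\|_{L^2}^2$ give global solutions \cite{Candy,ZhangZhao,Selberg}. Candy and Lindblad \cite{CandyLindblad} proved that small localised solutions of the Thirring model scatter with a logarithmic phase, and presented this as a first step towards the asymptotic behaviour in general. For large data one must also account for the \emph{solitary waves}
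$$ \psi(t,x)=e^{i\omega t}\phi(x-\beta t),\qquad \omega\in\RR,\quad |\beta|<1,\quad \phi\in L^2 .$$
The Thirring model is integrable, and inverse scattering gives a resolution into solitons and radiation under decay and spectral assumptions on the data \cite{Saalmann,HeLiuQu}. Without integrability, the results known to us for the massive equation treat small solutions, perturbations of a solitary wave, decay outside the light cone, or special classes of large data, see \cite{Pelinovsky,ComechPhanStefanov,HerrMaulenMunoz,CandyHerrNakanishi}. The main obstacle is that the energy is indefinite, so that the charge is the only quantity under control.

The soliton resolution conjecture \cite{Soffer,Tao}, in the form given to it by Komech, predicts that for a \emph{generic} equation with a given symmetry group all solutions are attracted to the corresponding solitary waves. For Dirac fields, such attraction is known when the nonlinearity is concentrated at a point or is of mean field type, see the survey \cite{KomechKopylova}. Here we prove a version of the conjecture for the translation invariant equation (\ref{eqn - dirac}). Fix $M>0$, and let
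$$ \mc{G}=\big\{g\in C^\infty(\RR^2\times\TT;\RR)\ \big|\ \|g\|_{C^2}\les M\big\} $$
with the complete metric topology of locally uniform convergence of all derivatives. If $M$ is large, $\mc{G}$ contains both models above. We measure dispersion by
$$ \|r\|_*=\sup_{|x_1-x_2|\les1}\Big|\int_{x_1}^{x_2}r\,dx\Big| .$$
A bounded sequence in $L^2$ tends to zero in this norm exactly when all its translates tend weakly to zero.

\begin{theorem}\label{thm - main}
For every $g$ in a dense $G_\delta$ subset of $\mc{G}$, and every solution of (\ref{eqn - dirac}) with $\psi(0)\in L^2$, there is a set $E\subset[0,\infty)$ with $|E\cap[0,T]|=o(T)$ and the following property. Given $t_n\to\infty$ with $t_n\notin E$, after passing to a subsequence there are $0\les J\les\infty$, solitary wave profiles $\phi_j$, and points $x_n^j$ with $|x_n^i-x_n^j|\to\infty$ for $i\neq j$, such that for each finite $k\les J$
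$$ \psi(t_n,x)=\sum_{j=1}^k\phi_j(x-x_n^j)+r_n^k(x),\qquad Q=\sum_{j=1}^k\|\phi_j\|_{L^2}^2+\|r_n^k\|_{L^2}^2+o(1). $$
The remainder satisfies $r_n^k(\cdot+x_n^j)\to0$ in $L^2_{loc}$ for $j\les k$, and
$$ \lim_{k\to J}\limsup_{n\to\infty}\|r_n^k\|_*=0. $$
\end{theorem}

This rests on a rigidity theorem. For $0<c\les\frac12$ and $0<L\les\infty$ put
$$ \mc{R}_c^L(\psi)=\iint_{(1-c)|t|\les|x|\les L}\frac{|\psi|^2}{1+|x|}\,dx\,dt, $$
and call a finite charge solution \emph{non-radiative} if $\mc{R}_c^\infty(\psi)<\infty$ for some $c$. This only forbids radiation at speeds close to that of light.

\begin{theorem}\label{thm - rigidity}
For every $g$ in a dense $G_\delta$ subset of $\mc{G}$, every non-radiative solution of (\ref{eqn - dirac}) is a solitary wave.
\end{theorem}

A finite charge solution with $\psi(t+T,x+\beta T)=e^{i\omega}\psi(t,x)$ and $|\beta|<1$ is non-radiative, so generically there are no breathers of any amplitude. Some restriction on $g$ is necessary in both theorems, since the Thirring model has breathers and the Gross-Neveu model has bi-frequency waves \cite{BoussaidComech}. The argument also identifies a defocusing regime. Let $\mc{G}^+$ be the closed subset of $\mc{G}$ on which
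\begin{equation}\label{eqn - defocusing}
g(a,b,0)\g0\g g(a,b,\pi).
\end{equation}

\begin{theorem}\label{thm - defocusing}
For every $g$ in a dense $G_\delta$ subset of $\mc{G}^+$, every finite charge solution satisfies $\|\psi(t)\|_*\to0$ as $t\to\infty$ outside a set of density zero.
\end{theorem}

These statements stop short of the strongest form of the conjecture. We discard a set of times, the solitary waves may depend on the sequence $t_n$, and we do not prove that the remainder scatters. Moreover the topology of $\mc{G}$ is local, so that a generic $g$ has no limit at zero amplitude (see Remark \ref{rem - uniform topology} for a version with a uniform topology). We make no claim about any prescribed $g$, or about the Lorentz invariant subclass.\\

As in the work of Martel-Merle \cite{MartelMerle} and Duyckaerts-Kenig-Merle \cite{DKM}, we show that limits of the solution do not radiate, and then classify the solutions which do not radiate. The first step usually relies on a positive energy. We replace this by an averaging argument along the flow lines of the charge.

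For the classification, Baire's theorem allows us to assume that $g$ has compact support. In the exterior region, a bilinear estimate based on Bony's interaction functional \cite{Bony} then shows that a non-radiative solution is a smooth free wave. In the interior region we add to $g$ a small term with a weak singularity. A solution which is not a solitary wave must then emit singularities along the characteristics, and these cannot reach the exterior. The delicate point is that the singularities emitted by identical copies of one piece of the solution may cancel. We exclude this by showing that the polynomial relations among the transport matrices between the copies are generically invariant under $SL_2(\RR)$. The principle that perturbations destroy breathers by radiation is classical \cite{Sigal,BMW,Denzler}, and generic nonexistence of a class of small Klein-Gordon breathers was proved in \cite{GGSZ}. Those arguments expand about a known or small solution, whereas here nothing is known about the solution in advance.

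\section{Null Coordinates}

Let $\xi=\frac12(t-x)$ and $\eta=\frac12(t+x)$, and put $F=(F_1,F_2)=i(\p_{\bar u}W,\p_{\bar v}W)$, with $F=0$ where $uv=0$. The equation reads
$$ \p_\eta u=iv+F_1,\qquad \p_\xi v=iu+F_2 .$$
The function $F$ is locally Lipschitz, and
\begin{equation}\label{eqn - F bounds}
|F_1|\lesa|u||v|^2,\qquad |D_uF_1|\lesa|v|^2,\qquad |D_vF_1|\lesa|u||v|.
\end{equation}
Each estimate in this section has a counterpart with $(u,\xi)$ and $(v,\eta)$ exchanged, which we use without comment. Implicit constants may depend on $M$ and on a bound for $Q$. By gauge invariance,
\begin{equation}\label{eqn - conservation}
\p_\eta|u|^2=-\p_\xi|v|^2=f,\qquad f=2\Re\big(\bar u(iv+F_1)\big),
\end{equation}
and where $uv\neq0$ the quantities $f$, $\p_\eta\arg u$ and $\p_\xi\arg v$ are functions of $I$. Integrating (\ref{eqn - conservation}) gives the conservation of $Q$, together with
\begin{equation}\label{eqn - flux}
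\int_{x_1}^{x_2}|\psi(t)|^2dx\les\int_{x_1-|t-t'|}^{x_2+|t-t'|}|\psi(t')|^2dx,\qquad 2\int_\RR|v(\xi,\eta)|^2d\eta\les Q.
\end{equation}
Following Delgado \cite{Delgado}, the flux bound and Gronwall's inequality yield
\begin{equation}\label{eqn - pointwise}
|u(\xi,\eta)|\lesa|u(\xi,\eta')|+|\eta-\eta'|^{\frac12}.
\end{equation}

By a \emph{solution} we mean a pair which satisfies the integrated equations along almost every characteristic, and which on each bounded set admits majorants $|u|\les U(\xi)$, $|v|\les V(\eta)$ with $U,V\in L^2_{loc}$. We always take $U,V\g1$. The next lemma is essentially known, compare \cite{Candy,ZhangZhao,Selberg}.

\begin{lemma}\label{lem - wellposed}
For $g\in\mc{G}$ and $\psi(0)\in L^2$ there is a unique solution. It lies in $C(\RR;L^2)$ and satisfies (\ref{eqn - flux}) and (\ref{eqn - pointwise}) for almost every $\xi$. If $g_n\to g$, and $\psi_n(0)\to\psi(0)$ in $L^2_{loc}$ with bounded charge, then $\psi_n(t)\to\psi(t)$ in $L^2_{loc}$, locally uniformly in $t$.
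\end{lemma}
\begin{proof}
Continuous compactly supported data have a continuous local solution by iteration along characteristics, and (\ref{eqn - pointwise}) makes it global. The same bound provides majorants $U=C(1+|u|_{t=0}|)$ and $V=C(1+|v|_{t=0}|)$ on any bounded set.

Let $\psi,\psi'$ be solutions for $g,g'$ with common majorants, let $(w_1,w_2)=\psi-\psi'$, and let $e=F^{g}(\psi)-F^{g'}(\psi)$. From (\ref{eqn - F bounds}),
$$ \p_\eta|w_1|^2+\p_\xi|w_2|^2\lesa V^2|w_1|^2+U^2|w_2|^2+V^{-2}|e_1|^2+U^{-2}|e_2|^2 .$$
Multiply by $\exp(-C\int_0^\xi U^2-C\int_0^\eta V^2)$ with $C$ large, and integrate over a characteristic triangle based on $t=0$. On this triangle we obtain
$$ \sup_t\|w(t)\|_{L^2}^2+\iint V^2|w_1|^2+U^2|w_2|^2\lesa\|w(0)\|^2_{L^2}+\iint V^{-2}|e_1|^2+U^{-2}|e_2|^2 .$$
By the equation, the right hand side also controls $\|w_1\|^2_{L^2_\xi L^\infty_\eta}+\|w_2\|^2_{L^2_\eta L^\infty_\xi}$. This gives uniqueness, and existence by approximation. The last integrand is $O(|u|^2|v|^2)$ and tends to zero pointwise as $g'\to g$, which gives the continuity statement.
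\end{proof}

Since the charge is critical, a weak limit of solutions need not be a solution. A bound on $\mc{R}_c^L$ restores compactness.

\begin{lemma}[Compactness]\label{lem - compactness}
Let $g_n\to g$ in $\mc{G}$, and let $\psi_n$ be corresponding solutions with bounded charge and $\mc{R}_c^{L_n}(\psi_n)\les K$, where $L_n\to\infty$. Then a subsequence of $\psi_n(0)$ converges in $L^2_{loc}$, and the limiting solution has $\mc{R}_c^\infty\les K$.
\end{lemma}
\begin{proof}
Fix a bounded interval $J$ and a large $L$. The strip $\xi\in J$ lies in $\{x\g(1-c)|t|\}$ for large $\eta$, and there $x\approx\eta$. Hence for large $n$ there is $\eta_n\in[0,L]$ with
\begin{equation}\label{eqn - small slice}
\int_J|u_n(\xi,\eta_n)|^2d\xi\lesa\frac{K}{\ln L}.
\end{equation}
By (\ref{eqn - pointwise}), the data obey $|u_n(\xi,-\xi)|\lesa|u_n(\xi,\eta_n)|+L^{1/2}$. As $L$ is arbitrary, $|\psi_n(0)|^2$ is uniformly integrable on bounded sets, and so are the squares of the majorants $U_n,V_n$.

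Let $\Delta_h$ denote the difference with step $h$ in $\xi$. For fixed $L$, the equation for $v_n$ now gives $|\Delta_hv_n|\les o(1)V_n(\eta)$ as $h\to0$, uniformly in $n$ and in $\xi\in J$, $|\eta|\les L$. Therefore
$$ |\p_\eta\Delta_hu_n|\lesa|v_n|^2|\Delta_hu_n|+o(1)U_n(\xi+h)V_n(\eta)^2, $$
and the flux bound implies
$$ |\Delta_hu_n(\xi,-\xi)|\les C|\Delta_hu_n(\xi,\eta_n)|+o(1)U_n(\xi+h) $$
with $C$ independent of $L$. The equation for $u_n$ also gives $|u_n(\xi+h,-\xi-h)-u_n(\xi+h,-\xi)|\les o(1)U_n(\xi+h)$. In view of (\ref{eqn - small slice}), the data $u_n(0)$ are equicontinuous in $L^2$ on compact subintervals of the interior of $J$. The same applies to $v_n(0)$, and we conclude by the Riesz criterion and Lemma \ref{lem - wellposed}.
\end{proof}

\section{Exterior Region}

Fix $0<\delta<1$. Let $X_\delta$ be the Fr\'echet space of smooth real functions supported in $\mc{B}_\delta=[\ln\delta,-\ln\delta]^2\times\TT$, and associate to a solution the set
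$$ \mc{O}=\big\{\delta<|u|<\delta^{-1},\ \ \delta<|v|<\delta^{-1}\big\}\subset\RR^{1+1}. $$
If $g\in X_\delta$ then $F(\psi)$ is bounded and vanishes off $\mc{O}$. Smallness of the charge in a region does not by itself keep $\mc{O}$ out of that region, because two narrow pulses can cross anywhere. We show that for non-radiative solutions this does not happen.

\begin{lemma}[Exterior Regularity]\label{lem - exterior}
There are constants $C_{k,n}$ such that, if $g\in X_\delta$ and $\psi$ is non-radiative, then for all large $n$, up to null sets,
\begin{equation}\label{eqn - n regular}
Q\les n,\qquad \mc{O}\subset\big\{|x|\les(1-\tfrac1n)|t|+n\big\},\qquad |\p^k\psi|\les C_{k,n}\ \text{ on }\big\{|x|>(1-\tfrac1n)|t|+n+1\big\}
\end{equation}
for every $k\g0$.
\end{lemma}
\begin{proof}
By symmetry it is enough to work in $x>0$. Let $\mc{R}_c^\infty(\psi)<\infty$ and $\Omega_R=\{x>(1-\frac c2)|t|+R\}$. If $(t,x)\in\Omega_0$ and $\ell=cx/6$, the box $[t,t+\ell]\times[x-2\ell,x+2\ell]$ lies in the domain of integration of $\mc{R}_c^\infty$. By (\ref{eqn - flux}), the charge in $[x-\ell,x+\ell]$ at time $t$ is bounded by a multiple of the contribution of this box. Thus
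\begin{equation}\label{eqn - locally small}
\lim_{R\to\infty}\sup_{(t,x)\in\Omega_R}\int\frac{|\psi(t,y)|^2}{\lr{x-y}^2}\,dy=0.
\end{equation}
Also, the charge in $(1-c)|t|\les x\les2|t|$ is integrable against $dt/\lr{t}$, and the charge in $x\g2|t|$ tends to zero. So there are sequences $T_\pm\to\infty$ along which
$$ \epsilon^2:=\sum_\pm\int_{x\g(1-c)T_\pm}|\psi(\pm T_\pm)|^2dx\longrightarrow0. $$

We next separate the fast waves. The equation is $\p_t\psi=i\mathsf{H}(D)\psi+F$, where
$$ \mathsf{H}(k)=\begin{pmatrix}-k&1\\1&k\end{pmatrix}. $$
With $\mathsf{e}(k)=\mathrm{sgn}(k)\lr{k}$ and $\mu(k)=k-\mathsf{e}(k)=O(|k|^{-1})$, the vectors $(1,\mu)$ and $(-\mu,1)$ are eigenvectors with eigenvalues $-\mathsf{e}$ and $\mathsf{e}$. Let $\Pi_+$ and $\Pi_-$ be the corresponding orthogonal projections, multiplied by a smooth cutoff which is $0$ for $|k|\les\lambda$ and $1$ for $|k|\g2\lambda$. Here $\lambda=\lambda(c)$ is large, and in particular $|1-\mathsf{e}'|\les c/8$ for $|k|\g\lambda$. The operators $\Pi_\pm$ are convolutions with finite measures. Let $\mc{K}_\pm(t,x)$ be the kernel of $e^{it\mathsf{H}}\Pi_\pm$, and $r=|(t,x)|$. If $|x\mp t|>c|t|/4$, the phase $xk\mp t\mathsf{e}(k)$ has derivative $\gtrsim r$, so the frequencies $|k|\approx2^j$ contribute $O(2^j\lr{2^jr}^{-N})$. Consequently
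\begin{equation}\label{eqn - kernel}
|\p_x^k\mc{K}_\pm(t,x)|\lesa_{c,k}r^{-1-k}\lr{r}^{-10}\qquad\text{when }|x\mp t|>\tfrac c4|t| .
\end{equation}

On the slab $-T_-\les t\les T_+$ define $\psi^\pm=(u^\pm,v^\pm)$ by
$$ \psi^\pm(t)=e^{i(t\mp T_\pm)\mathsf{H}}\Pi_\pm\big(\ind_{x\g(1-c)T_\pm}\psi(\pm T_\pm)\big)+\int_{\pm T_\pm}^te^{i(t-t')\mathsf{H}}\Pi_\pm(\ind_{\Omega_R}F)(t')\,dt'. $$
Then $\Pi_+\psi-\psi^+$ is produced by data and sources which lie outside $\Omega_R$ at later times. A forward ray from a point of $\Omega_R$ with velocity at least $1-c/4$ stays in $\Omega_R$. Hence, on $\Omega_R$, this difference only involves the kernel where (\ref{eqn - kernel}) applies. The data are at distance at least $R/2$, so their contribution tends to zero as $R\to\infty$. So does that of the sources: the bound in (\ref{eqn - kernel}) with $k=0$ is integrable on $\RR^{1+1}$, $|F|\lesa\ind_{\mc{O}}$, and by (\ref{eqn - locally small}) the measure of $\mc{O}$ in a ball of fixed radius centred in $\Omega_R$ tends to zero.

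Furthermore, $u-(\Pi_+\psi)_1$ is given by a multiplier of order $-1$. Its kernel belongs to $\lr{x}^{-1}L^2$, so this term is also small by (\ref{eqn - locally small}). The same reasoning, with time reversed, applies to $\psi^-$. Thus there is $R_0$, independent of $T_\pm$, such that for $R\g R_0$
\begin{equation}\label{eqn - large on O}
|u^+|\g\tfrac\delta2\quad\text{and}\quad|v^-|\g\tfrac\delta2\qquad\text{on }S_R:=\mc{O}\cap\Omega_R\cap\{-T_-\les t\les T_+\}.
\end{equation}

Let $\rho_\pm=|u^\pm|^2+|v^\pm|^2$ and $j_\pm=|u^\pm|^2-|v^\pm|^2$. Then $\p_t\rho_\pm+\p_xj_\pm=s_\pm$, where $s_\pm=2\Re\lr{\psi^\pm,\Pi_\pm(\ind_{\Omega_R}F)}$. Differentiating $\iint_{x<x'}\rho_+(x)\rho_-(x'+y)\,dx\,dx'$ in time gives, with norms taken on the slab,
\begin{equation}\label{eqn - bony}
\|u^+\,v^-(\cdot+y)\|_{L^2}^2\les\|v^+\,u^-(\cdot+y)\|_{L^2}^2+C\prod_\pm\big(\epsilon^2+\|s_\pm\|_{L^1}\big).
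\end{equation}
To justify this one first mollifies in $x$, noting that $v^+=\mu(D)u^+$ and $u^-=-\mu(D)v^-$ are bounded functions. In particular $B=\sup_y\|u^+v^-(\cdot+y)\|_{L^2}$ is finite. On frequencies $|k|\g\lambda$, the operator $\mu(D)$ is convolution with a function of $L^1$ norm $O(\lambda^{-1})$. Hence the first term on the right of (\ref{eqn - bony}) is $O(\lambda^{-4}B^2)$, and can be absorbed. By (\ref{eqn - large on O}) we have $|S_R|\lesa B^2$ and
$$ \|s_+\|_{L^1}\lesa\sup_y\iint_{S_R}|\psi^+(t,x+y)|\,|v^-(t,x)|\,dx\,dt\lesa|S_R|^{\frac12}B, $$
and likewise for $s_-$. We arrive at
$$ |S_R|^{\frac12}\lesa B\lesa\epsilon^2+|S_R|^{\frac12}B .$$
Therefore $|S_R|\lesa\epsilon^4$ whenever $|S_R|$ is below a fixed constant. Now $|S_R|$ is finite, continuous in $R$, and tends to zero as $R\to\infty$. For small $\epsilon$, a continuity argument gives $|S_{R_0}|\lesa\epsilon^4$. Letting $T_\pm\to\infty$, we find that $\mc{O}\cap\Omega_{R_0}$ is a null set.

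Finally take $n\g\max(2/c,R_0,Q,\|F\|_{L^\infty})$, and repeat the construction with $c$ replaced by $2/n$ and $R=n$. Now $\ind_{\Omega_R}F=0$, so $\psi^\pm\to0$ as $T_\pm\to\infty$, and
$$ \Pi_\pm\psi(t)=\int_{\pm\infty}^t\mc{K}_\pm(t-t')*F(t')\,dt'\qquad\text{on }\Omega_n. $$
By (\ref{eqn - kernel}), all $x$ derivatives of these functions are bounded on $\Omega_{n+1}$ in terms of $n$. The same is true of the low frequency part $(1-\Pi_+-\Pi_-)\psi$. The time derivatives are then bounded by the equation.
\end{proof}

We call a solution \emph{$n$-regular} if it satisfies (\ref{eqn - n regular}). This notion makes sense for any $g\in C^2$ supported in $\mc{B}_\delta$, and so do the estimates (\ref{eqn - F bounds})--(\ref{eqn - pointwise}).

\begin{lemma}\label{lem - regularity}
Let $m\g4$, and let $g\in C^m$ be supported in $\mc{B}_\delta$. Every $n$-regular solution is $C^{m-1}$, with local bounds depending only on $n$, $m$, $\delta$ and $\|g\|_{C^m}$. Hence if $g_j\to g$ in $C^m$, any corresponding $n$-regular solutions have a subsequence converging in $C^2_{loc}$ to an $n$-regular solution for $g$.
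\end{lemma}
\begin{proof}
Every characteristic enters the region where (\ref{eqn - n regular}) bounds $\psi$, so (\ref{eqn - pointwise}) bounds $\psi$ locally. We regard $\p_\eta u=iv+F_1$ as an ODE with smooth data, in which the parameter $\xi$ enters through $v$. Since $v$ is Lipschitz in $\xi$, so is $u$. By symmetry $\psi$ is continuous. Suppose that $\psi\in C^j$ with $j<m-1$. Then $\p_\eta u$ and $\p_\xi v$ are $C^j$, and differentiable dependence on parameters shows that $\p_\xi^{j+1}u$ is continuous. By symmetry $\psi\in C^{j+1}$, with bounds of the stated form.
\end{proof}

\section{Interior Region}

Let $X_\delta^+$ be the closed convex subset of $X_\delta$ defined by (\ref{eqn - defocusing}). Most of this section is taken up by the proof of the next result.

\begin{theorem}\label{thm - interior}
For $g$ in a residual subset of $X_\delta$, every non-radiative solution with $Q<\delta^{-2}-\delta^2$ either is a solitary wave, or has $f=0$ on $\mc{O}$. The same holds with $X_\delta^+$ in place of $X_\delta$.
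\end{theorem}

From now on points are written as $p=(\xi,\eta)$, and $I$ is viewed as a map from $\mc{O}$ to $\mc{B}_\delta$. Let
$$ \mc{O}'=\{p\in\mc{O}\ |\ f\neq0,\ \ \p_\eta|v|\neq0\}. $$
We will show that generically $dI$ has rank one on $\mc{O}'$, as it does for a solitary wave.

Let $D$ be an open rectangle in $(\xi,\eta)$ with rational corners and $\overline D\subset\mc{O}$. Given $\tau=(\tau_1,\dots,\tau_N)$ with $0=\tau_1<\dots<\tau_N$, write $p_j=p+(0,\tau_j)$. We say that $\psi$ \emph{repeats} on $(D,\tau)$ if
$$ p_j\in\mc{O}\quad\text{and}\quad I(p_j)=I(p)\qquad\text{for all }p\in D,\ 1\les j\les N. $$
The repetition is \emph{complete} if moreover $D\subset\mc{O}'$, $dI$ has rank two on $D$, and for each $p\in D$ the $p_j$ are the only points of $\mc{O}$ with the same values of $\xi$ and $I$ as $p$. The case $N=1$ is allowed.

\begin{lemma}\label{lem - repetition}
If $\psi$ is a smooth $n$-regular solution, and $dI$ has rank two somewhere in $\mc{O}'$, then $\psi$ has a complete repetition.
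\end{lemma}
\begin{proof}
The map $\Phi=(\xi,|v|^2):\mc{O}\to\RR^2$ is a local diffeomorphism on $\mc{O}'$. By Sard's theorem there is $p^*\in\mc{O}'$ at which $dI$ has rank two, and for which $\Phi(p^*)$ is a regular value. The points with the same $\xi$ and $I$ as $p^*$ form a compact discrete set. Let $\Phi_0^{-1},\dots,\Phi_l^{-1}$ be the local inverses of $\Phi$ at these points, the first being at $p^*$. By compactness, for $p$ near $p^*$ any point with the same $\xi$ and $I$ as $p$ is one of the $\Phi_i^{-1}\Phi(p)$. Each set $\{I\circ\Phi_i^{-1}\Phi=I\}$ is closed. So on some small rectangle near $p^*$, each of these identities holds either everywhere or nowhere.

Suppose it holds everywhere, and write $\Phi_i^{-1}\Phi(\xi,\eta)=(\xi,\sigma(\xi,\eta))$. Recall that $f$ is a function of $I$. Differentiating $|u|^2(\xi,\sigma)=|u|^2(\xi,\eta)$ in $\eta$, and the same identity for $|v|^2$ in $\xi$, we get from (\ref{eqn - conservation})
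$$ f\,\p_\eta\sigma=f,\qquad -f+(\p_\eta|v|^2)(\xi,\sigma)\,\p_\xi\sigma=-f. $$
Thus $\sigma-\eta$ is constant. It remains to take for $D$ a rational rectangle inside the lowest of these translates.
\end{proof}

We now describe how singularities travel along a line $\xi=\text{const}$. Identify $\CC$ with $\RR^2$, and let $\mc{P}(p',p)$ be the solution operator from $p$ to $p'$ of
$$ \p_\eta w=\mc{L}w,\qquad \mc{L}=D_uF_1(\psi). $$
The matrix $\mc{L}$ is trace free, as $F_1=i\p_{\bar u}W$. With $\zeta=u/|u|$, define for $p,p'\in\mc{O}$ on the same line
$$ G(p',p)=\zeta(p')^{-1}\mc{P}(p',p)\zeta(p)\in SL_2(\RR). $$
Inside $\mc{O}$, this solves a linear ODE whose coefficient $\zeta^{-1}\mc{L}\zeta-i\p_\eta\arg u$ depends only on $I$. So if $\psi$ repeats on $(D,\tau)$, then
\begin{equation}\label{eqn - same transport}
G(q_j,p_j)=G(q,p)\qquad\text{for }p,q\in D\text{ on the same line}.
\end{equation}
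Put $\mathbf{G}(p)=(G_1,\dots,G_{N-1})$, where $G_j=G(p_{j+1},p_j)$. For a polynomial $P$ in the entries of $\mathbf{G}$ and a trace free matrix $\Xi$, define
$$ Y_\Xi P(\mathbf{G})=\frac{d}{ds}\Big|_{s=0}P\big(G_1e^{s\Xi},\dots,G_{N-1}e^{s\Xi}\big). $$
We also need the matrix polynomial
$$ P_0(\mathbf{G})=1+G_{N-1}+G_{N-1}G_{N-2}+\dots+G_{N-1}\cdots G_1, $$
which satisfies $P_0(\mathbf{G}(p))=\sum_jG(p_N,p_j)$.

The singular perturbation is built from a smooth real function $h$ on a small open ball in the interior of $\mc{B}_\delta$, and a smooth $\chi\g0$ compactly supported in that ball. Put $H=h\circ I$ and
\begin{equation}\label{eqn - nu}
\nu=i\zeta^{-1}\p_{\bar u}h=\frac{i(\p_ah+i\p_\vartheta h)}{2|u|},\qquad \Xi_\nu w=\nu\,\Im(\bar\nu w).
\end{equation}
Note that $\nu$ is a function of $I$, and that the matrices $\Xi_\nu$, $\nu\in\CC$, span the trace free matrices. Given a closed rectangle $J\times J'\subset D$, and $\eta_*<\min J'$ with $J\times\{\eta_*\}\subset D$, consider the following conditions.
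\begin{enumerate}
\item[(a)] On $J\times J'$ the function $H$ is defined, $\p_\xi H\neq0$, and $\p_\eta^2H<0$. At some interior point $q=(\xi_0,\eta_0)$ we have $H=\p_\eta H=0$ and $\chi(I)>0$.
\item[(b)] If $(\xi,\eta)\in\mc{O}$, $\xi\in J$ and $I(\xi,\eta)\in\operatorname{supp}\chi$, then $\eta$ is interior to some $J'+\tau_j$. Also $\max J'+\tau_j<\eta_*+\tau_{j+1}$ for $j<N$.
\end{enumerate}
Among $n$-regular solutions, these conditions are open with respect to $(\psi,\tau)\in C^2_{loc}\times\RR^N$. The point $q$ is unique and varies continuously, since it is a nondegenerate zero of $(H,\p_\eta H)$.

\begin{lemma}[Emission of Singularities]\label{lem - emission}
Let $m\g4$, $g_0\in X_\delta$ and $\epsilon\neq0$, and set
\begin{equation}\label{eqn - cusp}
g=g_0+\epsilon\,e^{-2a-2b}\chi\,h_+^{m+\frac14}.
\end{equation}
Suppose that an $n$-regular solution for $g$ repeats on $(D,\tau)$ and satisfies (a) and (b). Then
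\begin{equation}\label{eqn - first relation}
P_0(\mathbf{G}(q))\,\nu(q)=0.
\end{equation}
If in addition a polynomial $P$ vanishes on $\mathbf{G}(D)$, then with $p=(\xi_0,\eta_*)$,
\begin{equation}\label{eqn - second relation}
Y_\Xi P(\mathbf{G}(p))=0\qquad\text{for }\ \Xi=G(q,p)^{-1}\,\Xi_{\nu(q)}\,G(q,p).
\end{equation}
\end{lemma}
\begin{proof}
Let $s=\p_\xi H(q)(\xi-\xi_0)$. Near $q$ we have $H=s+\frac12\p_\eta^2H(q)(\eta-\eta_0)^2+o(|s|+|\eta-\eta_0|^2)$, and $H$ is strictly concave in $\eta$. So there is $\kappa>0$ such that, for any continuous $\Psi$,
\begin{equation}\label{eqn - three quarters}
\int_{J'}H_+^{\frac14}\,\Psi\,d\eta=s^{\frac34}\big(\kappa\Psi(q)+o(1)\big)\qquad\text{as }s\downarrow0,
\end{equation}
while the integral vanishes at $s=0$. If it is Lipschitz in $\xi$, then $\Psi(q)=0$.

By Lemma \ref{lem - regularity} we have $\psi\in C^{m-1}$, and by the equation $\p_\xi^{m-1}v$ is $C^1$. The derivatives of $W$ of order less than $m$ are $C^1$. Those of order $m$ are $C^1$ apart from a nonzero multiple of $\chi h_+^{1/4}(Dh)^{\otimes m}$. Hence $w=\p_\xi^{m-1}u$ satisfies
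$$ \p_\eta w=\mc{L}w+\kappa_1\,\chi\,H_+^{\frac14}(\p_\xi H)^{m-1}\zeta\nu+e_1, $$
where $\kappa_1\neq0$ and $e_1$ is locally Lipschitz in $\xi$. Integrate this between two lines $\eta=\eta_\pm$ which for $\xi\in J$ lie in the exterior region, one at each end of the characteristic. On these lines $w$ is smooth in $\xi$. By (b) and the repetition, the integral in (\ref{eqn - three quarters}) is therefore Lipschitz for
$$ \Psi(z)=\big(\chi\,(\p_\xi H)^{m-1}\big)(z)\sum_{j=1}^N\mc{P}\big((\xi,\eta_+),z_j\big)\zeta(z_j)\nu(z),\qquad z=(\xi,\eta). $$
Thus $\Psi(q)=0$. Removing the invertible factor $\mc{P}((\xi_0,\eta_+),q_N)\zeta(q_N)$ gives (\ref{eqn - first relation}).

In the same way,
$$ \p_\xi^{m-2}\mc{L}=\kappa_2\,\chi\,H_+^{\frac14}(\p_\xi H)^{m-2}\zeta\,\Xi_\nu\,\zeta^{-1}+e_2 $$
with $\kappa_2\neq0$. Here $e_2$ and the lower order $\xi$ derivatives of $\mc{L}$ are locally Lipschitz in $\xi$. Let $p=(\xi,\eta_*)$ with $\xi\in J$. By (b), the segment from $p_j$ to $p_{j+1}$ contains $J'+\tau_j$ and meets no other translate of $J'$. Duhamel's formula and (\ref{eqn - same transport}) show that, up to Lipschitz functions of $\xi$,
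$$ \p_\xi^{m-2}G_j(p)=\kappa_2\,G_j(p)\int_{J'}\chi\,H_+^{\frac14}(\p_\xi H)^{m-2}\,G(z,p)^{-1}\,\Xi_{\nu(z)}\,G(z,p)\,d\eta. $$
The integral does not depend on $j$. Now differentiate the identity $P(\mathbf{G}(p))=0$ in $\xi$ a total of $m-2$ times. All terms other than $dP(\mathbf{G})\p_\xi^{m-2}\mathbf{G}$ are Lipschitz, so this term is as well. Applying (\ref{eqn - three quarters}) once more gives (\ref{eqn - second relation}).
\end{proof}

\begin{lemma}\label{lem - generic}
For $g$ in a residual subset of $X_\delta$, or of $X_\delta^+$, no $n$-regular solution has a complete repetition, for any $n$.
\end{lemma}
\begin{proof}
We claim that outside a meagre set of $g$, every complete repetition has the following two properties.
\begin{enumerate}
\item[(i)] $P_0$ vanishes on $\mathbf{G}(D)$.
\item[(ii)] If a polynomial $P$ with rational coefficients vanishes on $\mathbf{G}(D)$, then so does every $Y_\Xi P$.
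\end{enumerate}
There are countably many choices of $n$, $N$, $D$ and $P$, so we fix one, taking $P=0$ in the case of (i). Let $Z$ be the set of triples $(g,\psi,\tau)$ for which the property fails, with the separable metric topology of $C^4\times C^2_{loc}\times\RR^N$.

Consider a triple in $Z$ and a point $q\in D$. Take $h$ of the form
$$ h=\alpha_1\big(a-a(q)\big)+\alpha_2\big(b-b(q)\big)+\alpha_3\big(\vartheta-\vartheta(q)\big)-\alpha_4\big(b-b(q)\big)^2. $$
By (\ref{eqn - nu}), choosing $(\alpha_1,\alpha_3)$ amounts to choosing $\nu(q)\in\CC$. Since $\p_\eta b\neq0$, there is a unique $\alpha_2$ with $\p_\eta H(q)=0$, and $\p_\eta^2H(q)<0$ once $\alpha_4$ is large. Since $dI$ has rank two, $\p_\xi H(q)\neq0$ unless $\nu(q)$ lies on a certain real line.

If (i) fails, we choose $q$ and $\nu(q)$, the latter off this line, so that (\ref{eqn - first relation}) is false, and we put $\eta_*$ just below $\eta_0$. If (ii) fails at $p=(\xi_0,\eta_*)$, then $Y_{\Xi_\nu}P(\mathbf{G}(p))\neq0$ for a nonempty open set of $\nu$. Taking $q$ just above $p$, we can arrange that (\ref{eqn - second relation}) is false. In both cases we next choose a small rectangle $J\times J'$ about $q$. As the repetition is complete, (b) holds on the line $\xi=\xi_0$ if $\chi$ is supported close enough to $I(q)$. After shrinking $J$, both (a) and (b) hold.

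It follows that our triple is the centre of a closed ball $\mathfrak{B}$ with the following property. For all triples in $\mathfrak{B}$ with $\psi$ $n$-regular, the translates of $\overline D$ lie in $\mc{O}$, (a) and (b) hold, and the chosen identity (\ref{eqn - first relation}) or (\ref{eqn - second relation}) is false. Countably many such balls cover $Z$. So it suffices to show that the projection $Z_{\mathfrak{B}}$ of $Z\cap\mathfrak{B}$ onto $X_\delta$ is nowhere dense.

Otherwise, for some $m\g4$, the set $Z_{\mathfrak{B}}$ is dense in the part of $X_\delta$ lying in a $C^m$ ball about some $g_0$. For small $\epsilon\neq0$, the function (\ref{eqn - cusp}) is then a $C^m$ limit of elements of $Z_{\mathfrak{B}}$. By Lemma \ref{lem - regularity}, a subsequence of the corresponding triples converges to a triple in $\mathfrak{B}$. The limit is an $n$-regular solution for (\ref{eqn - cusp}) which repeats on $(D,\tau)$, and $P$ vanishes on $\mathbf{G}(D)$. This contradicts Lemma \ref{lem - emission}. For $X_\delta^+$ the argument is the same. The support of $\chi$ meets at most one of $\{\vartheta=0\}$ and $\{\vartheta=\pi\}$, so one sign of $\epsilon$ preserves (\ref{eqn - defocusing}), and $h_+^{m+1/4}$ can be approximated by nonnegative smooth functions. The claim is proved.

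It remains to see that (i) and (ii) are incompatible. For $N=1$ we have $P_0=1$, so let $N\g2$. Iterating (ii) over a rational basis of the trace free matrices, we find that $Y_\Xi^kP_0$ vanishes on $\mathbf{G}(D)$ for all $k$ and all real trace free $\Xi$. By analyticity in $s$,
$$ P_0\big(G_1e^{s\Xi},\dots,G_{N-1}e^{s\Xi}\big)=0\qquad\text{for all }s\in\RR,\ \mathbf{G}\in\mathbf{G}(D). $$
Fix such a $\mathbf{G}$ and a vector $e\neq0$. Pick a linear form $l$ with $l(e)=1$ and $l(G_je)\neq0$ for all $j$. Let $\Pi w=l(w)e$ and $\Xi=2\Pi-1$, so that $e^{s\Xi}=e^s\Pi+e^{-s}(1-\Pi)$. The coefficient of $e^{(N-1)s}$ in the last identity is $G_{N-1}\Pi\cdots G_1\Pi$. It maps $e$ to $\big(\prod_{j<N-1}l(G_je)\big)G_{N-1}e\neq0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm - interior}]
Take $g$ as in Lemma \ref{lem - generic}. A non-radiative solution is $n$-regular and smooth by Lemmas \ref{lem - exterior} and \ref{lem - regularity}. By Lemma \ref{lem - repetition}, $dI$ has rank one on $\mc{O}'$.

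Suppose first that $\mc{O}'\neq\emptyset$. Locally in $\mc{O}'$, the map $I$ is a function of $s=|v|^2$. As $f\neq0$, (\ref{eqn - conservation}) shows that $\p_\xi s=A_1(s)$ and $\p_\eta s=A_2(s)$ for nonvanishing functions $A_1,A_2$. Equality of mixed derivatives makes $A_1/A_2$ constant. Hence $I$ and $\p_\eta s$ are constant along a locally constant direction. Since these quantities determine membership of $\mc{O}'$, a line in this direction never leaves $\mc{O}'$. By (\ref{eqn - n regular}) the line is timelike.

We thus have a strip on which $\p_\beta I=0$, where $\p_\beta=\p_t+\beta\p_x$ and $|\beta|<1$. On this strip $\omega=\p_\beta\arg u=\p_\beta\arg v$ satisfies
$$ \p_\eta\omega=\p_\beta(\p_\eta\arg u)=0,\qquad \p_\xi\omega=\p_\beta(\p_\xi\arg v)=0, $$
so it is constant. The function $(\p_\beta-i\omega)\psi$ solves the linearised equation on $\RR^{1+1}$, and vanishes on a line transversal to both families of characteristics. By Gronwall's inequality it vanishes identically, and $\psi$ is a solitary wave.

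Suppose instead that $\mc{O}'=\emptyset$, but $f\neq0$ somewhere in $\mc{O}$. On $\mc{O}\cap\{f\neq0\}$ we have $\p_\eta|v|=0$, and hence $\p_\eta f=-\p_\xi\p_\eta|v|^2=0$. On a maximal $\eta$ segment in this set, $|v|>\delta$ and $f$ are constant, and $|u|^2$ runs linearly between $\delta^2$ and $\delta^{-2}$. At the end where $|u|=\delta$ we have $F=0$, so $|f|\les2\delta|v|$. The flux bound gives
$$ Q\g2|v|^2\,\frac{\delta^{-2}-\delta^2}{|f|}\g\delta^{-2}-\delta^2, $$
contrary to assumption.
\end{proof}

\subsection{Rigidity}
We can now prove Theorem \ref{thm - rigidity}. The proof applies equally to $\mc{G}^+$, using $X_\delta^+$. Let $\mc{N}_n(g)$ be the set of solutions with $Q\les n$ and $\mc{R}^\infty_{1/n}\les n$, and define
$$ \mc{D}(\psi)=\inf_{|\beta|\les1,\ \omega\in\RR}\int_0^1\big\|e^{-x^2}\big(\psi(s,x+\beta s)-e^{i\omega s}\psi(0,x)\big)\big\|_{L^2_x}^2\,ds. $$
Suppose that $\psi\neq0$ is non-radiative and $\mc{D}(\psi)=0$. By the Riemann-Lebesgue lemma, $\omega$ is bounded along a minimising sequence, so the infimum is attained. By uniqueness, $\psi(t,x)=e^{i\omega t}\psi(0,x-\beta t)$ for all $t$. If $|\beta|=1$ then $\mc{R}_c^\infty(\psi)=\infty$ for every $c$, so $\psi$ is a solitary wave. By Baire's theorem, it is therefore enough to show that the sets
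$$ \mc{U}_{n,k}=\big\{g\in\mc{G}\ \big|\ \mc{D}<\tfrac1k\text{ on }\mc{N}_n(g)\big\} $$
are open and dense. Openness follows from Lemmas \ref{lem - wellposed} and \ref{lem - compactness}, since $\mc{D}$ is an infimum of continuous functions, and hence upper semicontinuous.

For density, multiply a given element of $\mc{G}$ by a slowly varying cutoff in $(a,b)$ and by a constant just below one. This approximates it by a compactly supported function with $C^2$ norm less than $M$. For each small $\delta$, we can in turn approximate the latter by some $g\in\mc{G}\cap X_\delta$ for which Theorem \ref{thm - interior} holds. Solitary waves have $\mc{D}=0$. So it remains to check that if $\delta$ is small in terms of $n$, $k$ and $M$, then any $\psi\in\mc{N}_n(g)$ with $f=0$ on $\mc{O}$ has $\mc{D}(\psi)<\frac1k$.

Let $u_\delta=\min(\max(|u|,\delta),\delta^{-1})$. Almost everywhere, $\p_\eta u_\delta$ vanishes unless $u_\delta=|u|$ and $|v|\notin(\delta,\delta^{-1})$. In that case $|v|\les\delta(1+|v|^2)$. Thus
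$$ |\p_\eta u_\delta|\lesa|v|^2u_\delta+\delta(1+|v|^2). $$
For $|\eta-\eta'|\lesa\delta^{-1/2}$, Gronwall's inequality gives
$$ |u(\xi,\eta)|\lesa|u(\xi,\eta')|+\delta^{\frac12} $$
provided that $|u(\xi,\eta)|\les\delta^{-1}$. If $|u(\xi,\eta)|>\delta^{-1}$, the same bound follows from (\ref{eqn - pointwise}). Choosing $\eta'$ as in (\ref{eqn - small slice}) with $L=\delta^{-1/2}$, we see that on any fixed bounded set $\|u\|_{L^2_\xi L^\infty_\eta}\to0$ as $\delta\to0$, uniformly in $\psi$. The same holds for $\|v\|_{L^2_\eta L^\infty_\xi}$. As $Q\les n$, it follows that $\mc{D}(\psi)\to0$ uniformly. This proves Theorem \ref{thm - rigidity}.

\begin{remark}\label{rem - uniform topology}
The same proof works in the Fr\'echet space of those $g$ which tend to zero at infinity together with all their derivatives, with the topology of uniform convergence of each derivative. Theorems \ref{thm - main}, \ref{thm - rigidity} and \ref{thm - defocusing} therefore hold for that space as well.
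\end{remark}

\section{Asymptotic Behaviour}

To apply Theorem \ref{thm - rigidity} we must produce non-radiative solutions from an arbitrary one. The places to look are detected by
$$ A(t,x)=\int_{t-1}^{t+1}\int_{x-1}^{x+1}\min\big(|u|^2,|v|^2\big)\,dx'\,dt'. $$

\begin{lemma}\label{lem - vanishing}
If $\psi_n$ are solutions with bounded charge and $A_n(0,0)\to0$, then $\psi_n(0)\rightharpoonup0$ in $L^2(-1,1)$.
\end{lemma}
\begin{proof}
Let $\gamma\in C_0^\infty(\CC;\CC)$ be the identity on the unit disc, and $\gamma_\sigma=\sigma\gamma(\cdot/\sigma)$. The equation for $v_n$ gives
$$ \big|iu_n-\p_\xi\gamma_\sigma(v_n)\big|\lesa|u_n|\ind_{|v_n|\g\sigma}+\sigma|u_n|^2. $$
On the square $(-1,1)^2$, the first term on the right tends to zero in measure and is bounded in $L^2$, so it tends to zero in $L^1$. Letting $\sigma\to0$, we find that $u_n\to0$ on the square in the sense of distributions.

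To pass to the slice $t=0$, note that $|u_n(\xi,s-\xi)-u_n(\xi,-\xi)|\lesa U_n(\xi)\int_{-\xi}^{s-\xi}V_n^2$. As a function of $\xi$, the last integral is locally $O(s)$ in $L^1$ and $O(1)$ in $L^\infty$. So the difference is $O(s^{1/2})$ in $L^1_{loc}$, uniformly in $n$. Averaging over small $s>0$ gives the result for $u_n$, and $v_n$ is symmetric.
\end{proof}

The next lemma takes the place of a Morawetz estimate. Its proof uses nothing about the equation beyond (\ref{eqn - conservation}) and approximation by continuous solutions. We write $\psi_{t,x}=\psi(t+\cdot,x+\cdot)$.

\begin{lemma}[Averaging Along Flow Lines]\label{lem - averaging}
Given $Q_0,\epsilon,\gamma>0$ there are $c,K>0$ with the following property. For every solution with $Q\les Q_0$ and every $T\g10$, all $t\in[0,T]$ outside a set of measure at most $\gamma T$ satisfy, for every $x\in\RR$,
$$ A(t,x)>\epsilon\qquad\Longrightarrow\qquad\mc{R}_c^{T/4}(\psi_{t,x})\les K. $$
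\end{lemma}
\begin{proof}
By Lemma \ref{lem - wellposed} and Fatou's lemma we may assume that the data are continuous and compactly supported. We may also assume that $\sigma=\epsilon/Q_0\les1$. For $0<m<Q$, let $X(t,m)$ be the least $x$ with $\int_{-\infty}^x|\psi(t)|^2=m$. Then $X(t,\cdot)$ pushes $dm$ forward to $|\psi(t)|^2dx$. By (\ref{eqn - flux}), $X$ is $1$-Lipschitz in $t$. Differentiating its defining relation gives, for almost every $(t,m)$,
$$ d(t,m):=1-|\p_tX|=\frac{2\min(|u|^2,|v|^2)}{|\psi|^2}(t,X). $$
Call $(t,m)$ \emph{slow} if $\int_{t-1}^{t+1}d(t',m)\,dt'\g\sigma$. If $A(t,x)>\epsilon$, then
$$ \int_{|X(t,m)-x|\les2}\int_{t-1}^{t+1}d(t',m)\,dt'\,dm\g2\epsilon. $$
The inner integral is at most $2$, and so
\begin{equation}\label{eqn - many slow}
\big|\{m\ |\ (t,m)\text{ is slow},\ |X(t,m)-x|\les2\}\big|\g\tfrac\epsilon2 .
\end{equation}

Let $c$ be small. Call $(t,m)$, with $t\in[0,T]$, \emph{timelike} if
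$$ |X(t',m)-X(t,m)|\les(1-4c)|t'-t|+1\qquad\text{for all }t'\in[-T,2T]. $$
Fix $m$. If $t$ is not timelike, it is an endpoint of an interval $J\subset[-T,2T]$ with $\int_Jd\,dt'<4c|J|-1$. In particular $4c|J|>1$. The slow times in the open $1$-neighbourhood of $J$ then have measure at most $4+2\sigma^{-1}\int_Jd\lesa c|J|/\sigma$. These neighbourhoods cover the closure of the set of times which are not timelike, and there is a finite subcover with overlap at most two. Hence
\begin{equation}\label{eqn - not timelike}
\big|\{t\in[0,T]\ |\ (t,m)\text{ is slow but not timelike}\}\big|\lesa cT/\sigma.
\end{equation}

Next we bound the integral of $\mc{R}_{2c}^{T/2}(\psi_{t,X(t,m)})$ over the timelike $t$. Only points $(t',x')$ with $t'\in[-T,2T]$ contribute. Fix one, and let $r=|x'-X(t',m)|$. It contributes at time $t$ only if $|x'-X(t,m)|\g(1-2c)|t'-t|$. For timelike $t$ this forces
$$ 2c|t'-t|\les r+1\qquad\text{and}\qquad r\les3|x'-X(t,m)|. $$
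So the point contributes for a time at most $(r+1)/c$, with weight at most $3/(1+r)$. By Fubini's theorem,
\begin{equation}\label{eqn - fubini}
\int_{\{t\text{ timelike}\}}\mc{R}_{2c}^{T/2}(\psi_{t,X(t,m)})\,dt\lesa Q_0T/c.
\end{equation}

Call $(t,m)$ \emph{bad} if it is slow and $\mc{R}_{2c}^{T/2}(\psi_{t,X(t,m)})>K'$. By (\ref{eqn - not timelike}) and (\ref{eqn - fubini}), we can choose first $c$ and then $K'$ so that the bad pairs have measure at most $\gamma\epsilon T/2$. Outside a set of times of measure at most $\gamma T$, the bad $m$ then have measure less than $\epsilon/2$. At such a time, if $A(t,x)>\epsilon$, then (\ref{eqn - many slow}) provides $X$ with $|X-x|\les2$ and $\mc{R}_{2c}^{T/2}(\psi_{t,X})\les K'$. Where $|t'-t|\g2/c$, the domain of $\mc{R}_c^{T/4}(\psi_{t,x})$ is contained in that of $\mc{R}_{2c}^{T/2}(\psi_{t,X})$. Hence $\mc{R}_c^{T/4}(\psi_{t,x})\les3K'+4Q_0/c$.
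\end{proof}

\begin{proof}[Proof of Theorem \ref{thm - main}]
Let $g$ be as in Theorem \ref{thm - rigidity}, and let $\psi$ have charge $Q$. On bounded subsets of $L^2$, the norm $\|e^{-x^2}\cdot\|_{L^2}$ metrises convergence in $L^2_{loc}$, and we use it to measure distances. Let $\Sigma_\epsilon$ be the set of profiles of solitary waves with charge at most $Q$ and $A(0,0)\g\epsilon$.

For such a wave, $A(t,\beta t)$ and $\mc{R}_c^L(\psi_{t,\beta t})$ do not depend on $t$. So Lemma \ref{lem - averaging}, applied with $\epsilon/2$ and $\gamma=\frac12$, gives a uniform bound on some $\mc{R}_c^\infty$. By Lemma \ref{lem - compactness} and Theorem \ref{thm - rigidity}, $\Sigma_\epsilon$ is compact.

Let $E_{\epsilon,\epsilon'}$ be the set of $t\g0$ for which there is $x$ with
$$ A(t,x)>\epsilon,\qquad \operatorname{dist}\big(\psi(t,x+\cdot),\Sigma_\epsilon\big)>\epsilon'. $$
Given $\gamma>0$, take $c$ and $K$ from Lemma \ref{lem - averaging}. By Lemma \ref{lem - compactness} and Theorem \ref{thm - rigidity}, there is $L$ such that any solution with charge at most $Q$, $A(0,0)\g\epsilon$ and $\mc{R}_c^L\les K$ has data within $\epsilon'$ of $\Sigma_\epsilon$. Hence $|E_{\epsilon,\epsilon'}\cap[0,T]|\les\gamma T$ for large $T$, and $E_{\epsilon,\epsilon'}$ has density zero. A diagonal argument gives one set $E$ of density zero which contains each $E_{1/j,1/k}$ up to a bounded set.

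Now let $t_n\to\infty$ outside $E$, and suppose that $\psi(t_n,y_n+\cdot)\rightharpoonup\phi\neq0$. Choose $y$ with $\phi\not\equiv0$ on $(y-1,y+1)$. Lemma \ref{lem - vanishing} gives $\liminf A(t_n,y_n+y)>\frac1j$ for some $j$. So the distance from $\psi(t_n,y_n+y+\cdot)$ to the compact set $\Sigma_{1/j}$ tends to zero. We conclude that $\phi$ is the profile of a solitary wave, and that the convergence holds in $L^2_{loc}$.

The rest is the usual extraction of profiles \cite{Gerard}. Put $r_n^0=\psi(t_n)$, and suppose that $r_n^k$ has been defined. If $\alpha_k=\limsup\|r_n^k\|_*$ is zero, we stop and set $J=k$. Otherwise, along a subsequence, there are $x_n^{k+1}$ with
$$ r_n^k(\cdot+x_n^{k+1})\rightharpoonup\phi_{k+1},\qquad\|\phi_{k+1}\|_{L^2}\g\alpha_k/2. $$
Since $r_n^k(\cdot+x_n^j)\rightharpoonup0$ for $j\les k$, we have $|x_n^{k+1}-x_n^j|\to\infty$. Thus $\phi_{k+1}$ is also the weak limit of $\psi(t_n,\cdot+x_n^{k+1})$, and the previous paragraph applies to it. Weak convergence gives the expansion of the charge. Hence $\sum\alpha_k^2\les4Q$, and a diagonal subsequence has all the stated properties.
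\end{proof}

\begin{proof}[Proof of Theorem \ref{thm - defocusing}]
Theorem \ref{thm - rigidity}, and with it Theorem \ref{thm - main}, holds for a dense $G_\delta$ subset of $\mc{G}^+$. The $g$ for which both inequalities in (\ref{eqn - defocusing}) are everywhere strict also form a $G_\delta$ set. This set is dense, as one sees by taking convex combinations with a small multiple of $\cos\vartheta$. It suffices to show that such a $g$ has no nonzero solitary wave, for then $J=0$ along every sequence.

A nonzero profile $\phi=(\phi_1,\phi_2)$ is an $L^2$ solution of an autonomous locally Lipschitz ODE. So it never vanishes, and it tends to zero at $\pm\infty$. The ODE has the first integrals
$$ (1-\beta)|\phi_1|^2-(1+\beta)|\phi_2|^2,\qquad 2\Re(\phi_1\bar\phi_2)+W(\phi)-\omega|\phi|^2, $$
and both must be zero. Hence $|\phi_2|/|\phi_1|$ is constant, and so is $\cos\vartheta+\frac12|\phi_1\phi_2|g$. Evaluating at infinity, the second constant lies in $[-1,1]$. By the strict form of (\ref{eqn - defocusing}), $\vartheta$ never equals $0$ or $\pi$, so $\sin\vartheta$ has a fixed sign. On the other hand, (\ref{eqn - conservation}) gives
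$$ (\ln|\phi_1|)'=\frac{\sin\vartheta}{\sqrt{1-\beta^2}}+O(|\phi|^2). $$
The error is integrable, so $|\phi_1|$ is bounded away from zero at one end of the line. This contradiction completes the proof.
\end{proof}

\end{document}
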